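\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\allowdisplaybreaks

\title{\textbf{Boundary Unique Continuation for Elliptic Homogenization Problems in Lipschitz Domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Carleman estimates up to a Lipschitz boundary for scalar elliptic operators with measurable $\e$-periodic leading coefficients and bounded lower order terms, under the Dirichlet condition. The weight has only to satisfy the classical conditions for the homogenized operator, and the large parameter may reach $c/\e$. The main consequence is a doubling inequality up to the boundary of convex and $C^{1,\mathrm{Dini}}$ domains: a solution with doubling index $N$ at one scale has index at most $CN$ at all smaller scales down to $CN\e$. Both thresholds are optimal, and the boundary may be arbitrarily rough below the scale $\e$. We also obtain lower bounds for Cauchy data and the Donnelly--Fefferman doubling bound for Dirichlet eigenfunctions.
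\end{abstract}

\section{Introduction and main results}

This paper is concerned with quantitative unique continuation at the boundary for the operators
\[
\mathcal L_\e=-\dv\big[A(x/\e)\nabla+V\big]+W\cdot\nabla+q,\qquad \e>0,
\]
acting on real scalar functions in $\R^d$, $d\ge2$. The coefficients are real and measurable, and we impose
\begin{itemize}
\item ellipticity: for some $\mu\in(0,1]$ and all $y,\xi\in\R^d$,
\begin{equation}\label{a1}
A(y)\xi\cdot\xi\ge\mu|\xi|^2,\qquad |A(y)|\le\mu^{-1};
\end{equation}
\item periodicity with respect to a lattice $\Gamma$:
\begin{equation}\label{a2}
A(y+z)=A(y)\qquad\text{for } z\in\Gamma;
\end{equation}
\item boundedness: for some $M\ge1$,
\begin{equation}\label{a3}
|V|+|W|+|q|\le M .
\end{equation}
\end{itemize}
The matrix $A$ need not be symmetric, and $V,W,q$ need not be periodic. Put $L_\e=-\dv(A(x/\e)\nabla)$, and let $L_0=-\dv(\widehat A\nabla)$ be its homogenized operator. After a linear change of variables we may and do assume that $L_0=-\Delta$.

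The set $\Omega$ is a Lipschitz domain, possibly unbounded. Precisely, for every $x_0\in\overline\Omega$ it coincides in $B(x_0,r_0)$, after a rotation, with the region above the graph of an $M$-Lipschitz function. Let $n$ be its outward unit normal and $\Sigma_r=\{x\in\Omega:\dist(x,\partial\Omega)>r\}$. The equation is posed in an arbitrary open set $\Omega_\e$ with
\begin{equation}\label{a4}
\Sigma_\e\subset\Omega_\e\subset\Omega ,
\end{equation}
the main case being $\Omega_\e=\Omega$. Functions are always extended by zero. We call $u\in L^2(B)$ a \emph{Dirichlet solution} in a ball $B$ if $\psi u\in H^1_0(\Omega_\e)$ for every $\psi\in C_0^\infty(B)$ and $\mathcal L_\e u=0$ in $\Omega_\e\cap B$.

Convergence rates in Lipschitz domains were obtained by Kenig, Lin and Shen \cite{KLS}, Shen \cite{Sh} and Xu \cite{Xu}. The last paper gives an $L^2$ error of order $\e\ln(1/\e)$ for measurable symmetric coefficients with lower order terms. Such a rate says nothing about a solution in a region where it is smaller than the error. If a solution decreases by the factor $e^{-N}$ from a ball of radius $2r$ to a ball of radius $r$, a direct use of the rate requires $r\ge\e e^{CN}$. We ask how far the boundary behavior of harmonic functions really survives homogenization, and show that the answer is $r\ge CN\e$.

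\subsection{Main results}

Let $\varrho\ge0$ be nondecreasing with $\int_0^1\varrho(t)\,dt/t<\infty$. We consider points $x_0\in\overline\Omega$ such that
\begin{equation}\label{a5}
(x-x_0)\cdot n(x)\ge-|x-x_0|\,\varrho(|x-x_0|)\qquad\text{for a.e. }x\in\partial\Omega\cap B(x_0,r_0).
\end{equation}
This holds with $\varrho=0$ at every point of a closed convex domain, and at the vertex of a Lipschitz cone. It also holds, with one $\varrho$ and a small $r_0$, at every point of the closure of a bounded $C^{1,\mathrm{Dini}}$ domain. Indeed, if $P$ is a boundary point nearest to $x_0$, then $|x-P|\le2|x-x_0|$ and $(x-x_0)\cdot n(x)\ge(x-P)\cdot n(x)$.

\begin{thm}[Doubling inequality]\label{T1}
Assume \eqref{a1}--\eqref{a5}. There are $R_0,C>0$, depending only on $d,\mu,\Gamma,M,r_0$ and $\varrho$, with the following property. Let $R\le R_0$ and $N\ge1$, and let $u$ be a Dirichlet solution in $B(x_0,R)$ with
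\[
\|u\|_{L^2(B(x_0,R))}\le e^N\|u\|_{L^2(B(x_0,R/2))}.
\]
Then
\begin{equation}\label{doub}
\|u\|_{L^2(B(x_0,2r))}\le e^{CN}\|u\|_{L^2(B(x_0,r))}\qquad\text{whenever}\quad CN\e\le r\le R/2 .
\end{equation}
\end{thm}

The theorem rests on the following estimate, which is valid in every Lipschitz domain.

\begin{thm}[Carleman estimate]\label{T2}
Assume \eqref{a1}--\eqref{a4}. Let $u\in H^1_0(\Omega_\e)$ have compact support and satisfy $\mathcal L_\e u=f+\dv F$ in $\Omega_\e$, with $f,F\in L^2$. Let $U$ be the $r_0$-neighborhood of $\supp u$, and let $0<\kappa\le1$. Suppose that $\phi\in C^3(U)$ satisfies $|\nabla\phi|\ge1/M$ and $|\nabla^j\phi|\le M$ for $j=1,2,3$, and that, with $\nu=\nabla\phi/|\nabla\phi|$,
\begin{align}
\nabla^2\phi(\nu,\nu)+\nabla^2\phi(\xi,\xi)&\ge\kappa&&\text{in $U$, for all unit vectors }\xi\perp\nu,\label{H}\\
\nabla\phi\cdot n&\le-\kappa&&\text{a.e. on }\partial\Omega\cap U.\label{T}
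\end{align}
Then for $C\kappa^{-3}\le\tau\le c\kappa^{16}\e^{-1}$ we have
\begin{equation}\label{car}
\kappa\tau\int_U e^{2\tau\phi}\big(\tau^2u^2+|\nabla u|^2\big)\,dx\le C\int_Ue^{2\tau\phi}\big(f^2+\tau^2|F|^2\big)\,dx ,
\end{equation}
where $C,c>0$ depend only on $d,\mu,\Gamma,M$ and $r_0$.
\end{thm}

Condition \eqref{H} is H\"ormander's condition for $L_0$, and \eqref{T} is the usual sign condition for the Dirichlet problem. The exponents $3$ and $16$ have no significance. It matters only that the dependence on $\kappa$ is polynomial.

The first consequence bounds the Cauchy data from below. For rough coefficients and boundaries, the mean energy in the boundary layer takes the place of $\int|\partial u/\partial n|^2dS$.

\begin{cor}[Cauchy data]\label{C1}
In the situation of Theorem \ref{T1}, let $x_0\in\partial\Omega$. Then for $CN\e\le r\le R/2$,
\[
\frac1\e\int_{B(x_0,r)\setminus\Sigma_{2\e}}|\nabla u|^2\,dx\ge\frac{e^{-CN}}{r^3}\int_{B(x_0,r)}u^2\,dx .
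\]
\end{cor}

\begin{cor}[Eigenfunctions]\label{C2}
Let $\Omega$ be a bounded convex or $C^{1,\mathrm{Dini}}$ domain, and assume \eqref{a1}, \eqref{a2} and \eqref{a4}. If $u\in H_0^1(\Omega_\e)$ is nonzero and $L_\e u=\lambda u$ in $\Omega_\e$, then
\[
\|u\|_{L^2(B(x,2r))}\le e^{C\sqrt\lambda}\|u\|_{L^2(B(x,r))}\qquad\text{for all }x\in\overline\Omega\text{ and }r\ge C\e\sqrt\lambda,
\]
where $C$ depends only on $d,\mu,\Gamma$ and $\Omega$.
\end{cor}

\begin{remark}[Optimality]
Homogeneous harmonic polynomials show that the exponent in \eqref{doub} cannot be smaller than linear in $N$. To see that the thresholds are optimal, take $\mathcal L_\e=-\Delta$, $\Omega=\{x_d>0\}$ and $\Omega_\e=\Omega\setminus\{x_d=\e\}$. Let $u=e^{\pi x_1/\e}\sin(\pi x_d/\e)$ for $0<x_d<\e$, and $u=0$ elsewhere.

With $x_0=(R/8)e_d$ and $\e\ll R$, the hypothesis of Theorem \ref{T1} holds with $N=CR/\e$. But $u$ vanishes in $B(x_0,R/10)$ and not in $B(x_0,R/5)$. So \eqref{doub} fails at a radius $r=cN\e$.

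The weight $\phi=x_d-x_1+10x_d^2-|x'|^2$ satisfies \eqref{H} and \eqref{T} near the origin. For $\tau=\pi/\e$ we have $|e^{\tau\phi}u|\approx e^{-\tau|x'|^2}\sin(\pi x_d/\e)$ in the strip. If $u$ is multiplied by a fixed cut-off function, the right side of \eqref{car} is therefore exponentially small, while the left side is not. So \eqref{car} fails at $\tau=\pi/\e$.

For $d\ge4$ the coefficients alone force the threshold $N\e$, even when $\Omega_\e=\Omega$. As observed in \cite{AKS2}, Filonov's example \cite{Fi} yields a periodic equation with an exponentially growing solution supported in a tube.
\end{remark}

For the Laplacian, boundary doubling inequalities are due to Adolfsson, Escauriaza and Kenig \cite{AEK} in convex domains, and to Adolfsson and Escauriaza \cite{AE} and Kukavica and Nystr\"om \cite{KN} in $C^{1,\mathrm{Dini}}$ domains. The eigenfunction bound for a fixed smooth metric is due to Donnelly and Fefferman \cite{DF}. These results do not apply to measurable coefficients, and for smooth $A$ their constants blow up as $\e\to0$.

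In homogenization, the first doubling inequality was proved by Lin and Shen \cite{LS}, with an implicit constant. It was made quantitative in \cite{KZ,AKS1,KZZ}. Armstrong, Kuusi and Smart \cite{AKS2} reached the scale $CN\e$ with the constant $e^{CN\log N}$, for symmetric $A$ and no lower order terms. Zhang \cite{Zh} proved a Carleman-type inequality for solutions obeying a growth condition. All of these are interior results. The strongest use large-scale analyticity, that is, corrector expansions of very high order, and a boundary destroys the periodicity on which those expansions depend.

Theorem \ref{T1} includes interior points, but its subject is the boundary, where we know of no earlier quantitative result of this kind. We do not treat systems or the Neumann condition.

\subsection{Notation in the paper}\label{not}
\begin{itemize}
\item $B_r=B(0,r)$. The norm and inner product of $L^2(E)$ are $\|\cdot\|_E$ and $\langle\cdot,\cdot\rangle_E$, and the subscript is dropped when $E=\R^d$. The Fourier multiplier with symbol $b$ is $\Op(b)$.
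\item $D=\{x_d>\gamma(x')\}$ with $\gamma$ $M$-Lipschitz. We put $\delta(x)=(x_d-\gamma(x'))_+$ and $M'=\sqrt{1+M^2}$.
\item $D_\e\subset D$ is an open set containing $\{\dist(x,D^c)>\e\}$, and hence $\{\delta>M'\e\}$. If $\Omega=D$ in $B(x_0,r_0)$ and $\e<r_0/2$, the choice $D_\e=(\Omega_\e\cap B(x_0,r_0/2))\cup\{\dist(x,D^c)>\e\}$ agrees with $\Omega_\e$ in $B(x_0,r_0/2)$.
\item For $\tau\ge1$ we set
\[
s=(\e\tau)^{1/8},\qquad \omega=(1+\tau\delta)^{-1},\qquad\|v\|_\tau^2=\|\nabla v\|^2+\tau^2\|v\|^2 .
\]
\item $\|g\|_*=\tau\sup\{|\langle g,\varphi\rangle|:\varphi\in H_0^1(D_\e),\ \|\varphi\|_\tau\le1\}$. Thus $\|f+\dv F\|_*\le\|f\|+\tau\|F\|$.
\item In Sections 2--4 we also allow $D=D_\e=\R^d$. Then $\omega=0$, and all boundary terms are omitted.
\end{itemize}
Constants are always independent of $\e,\tau,\kappa,N$ and $\Omega_\e$.

\subsection{Outline of the proof of \eqref{car}}

Let $v=e^{\tau\phi}u$. A weighted convergence rate produces a function $w$, close to $v$, which solves the conjugated homogenized equation with an error of size $s\tau^2\|v\|$. The Carleman estimate for $L_0$ can only absorb $c\tau^{3/2}\|v\|$. Since $s$ is merely a small constant when $\tau\approx1/\e$, this is far from enough.

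We therefore use the structure of the error. Modulo terms that can be absorbed, it consists of a Fourier multiplier applied to $w$ and a term concentrated near the boundary. We add the multiplier to the homogenized operator. In the commutator argument it then enters only through commutators, which gain a factor $1/\tau$. The boundary term is bounded by $s\tau^2\|\omega w\|$, and \eqref{T} yields a Hardy inequality that controls $\tau^2\|\omega w\|$ with no loss in $\tau$. No boundary corrector is needed.

\subsection{Sketch of the proof of \eqref{doub}}

We use the weight $-\log|x-x_0|$, slightly convexified and tilted into the domain. At distance $t$ from $x_0$ the size of the modification is $k(t)$. The doubling index stays comparable to $N$ because $\int k(t)\,dt/t$ is bounded, and this is where the polynomial dependence on $\kappa$ is used. Theorem \ref{T2} handles the scales between $r$ and $r\tau^5$, where $\tau=CN$. At larger scales the homogenization error is small enough to be absorbed directly.

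\subsection{Source of the ideas}

The smoothing operator and the boundary layer argument in Lemma \ref{rate} come from \cite{Su,Sh,Xu}, and the translation argument there is Savar\'e's \cite{Sa}. Conjugating resolvents by exponential weights is the method of Combes--Thomas and Agmon. The cell problem of Lemma \ref{cell} is a variant of the Bloch method \cite{CV}. The commutator argument is H\"ormander's \cite{Ho}, and convexified logarithmic weights appear in \cite{KT}. Restoring star-shapedness by a Dini correction goes back to \cite{AE,KN}. Carleman estimates with a parameter limited by the mesh size are known for difference operators \cite{BHL,FRRS}, and boundaries that are rough at the scale $\e$ were studied in \cite{KP,Zg}. Lemmas \ref{red} and \ref{model}, which turn a convergence rate into a Carleman estimate, appear to be new.

Section 2 collects preliminary facts, and Section 3 proves the weighted rates and the reduction lemma. Theorem \ref{T2} is proved in Section 4. Theorem \ref{T1} and the corollaries are proved in Section 5.

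\section{Preliminaries}

Let $Y$ be a period cell. The correctors $\chi_j\in H^1_{per}(Y)$ have mean zero and solve $\dv A(e_j+\nabla\chi_j)=0$, and $\widehat Ae_j$ is the mean of $A(e_j+\nabla\chi_j)$. For a fixed $\zeta\in C_0^\infty(\R^d)$ with integral one, let $S_\e$ be convolution with $\e^{-d}\zeta(\cdot/\e)$. We recall two facts from \cite{Sh} and \cite[Section 2]{Xu}. There are $E_{kij}\in H^1_{per}(Y)$, with norms at most $C$, such that
\begin{equation}\label{flux}
\big(A(e_j+\nabla\chi_j)-\widehat Ae_j\big)_i=\partial_kE_{kij},\qquad E_{kij}=-E_{ikj}.
\end{equation}
Moreover, for every periodic $g$,
\begin{equation}\label{smooth}
\|g(\cdot/\e)S_\e f\|\le C\|g\|_Y\|f\| .
\end{equation}
We shall also use, for Lipschitz $\psi$ and with $A_\e=A(\cdot/\e)$, the product rule
\begin{equation}\label{prod}
\mathcal L_\e(\psi u)=\psi\mathcal L_\e u-\dv(uA_\e\nabla\psi)-A_\e\nabla u\cdot\nabla\psi+u(W-V)\cdot\nabla\psi .
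\end{equation}

Dirichlet resolvents are regarded as operators on $L^2(\R^d)$: we restrict the datum and extend the solution by zero.

\begin{lemma}\label{rate}
For $\Lambda>0$, let $R_\e$ be the inverse of $L_\e+\Lambda^2$ on $H_0^1(D_\e)$, and $R_0$ that of $L_0+\Lambda^2$ on $H_0^1(D)$. Then $\|R_\e-R_0\|\le C(\e\Lambda)^{1/2}\Lambda^{-2}$.
\end{lemma}

\begin{proof}
By scaling we may take $\Lambda=1$, and then $\e\le1$. Let $\|f\|=1$ and $u_0=R_0f$. If $h_d\ge M|h'|$, then $y=u_0-u_0(\cdot-h)$ belongs to $H^1_0(D)$. Translations preserve the $H^1$ norm, so
\[
\|y\|_{H^1}^2=2\langle u_0,y\rangle_{H^1}=2\langle f,y\rangle\le C|h| .
\]
Choose $\zeta$ supported in $\{h_d\ge M|h'|+M'\}$ and put $u_1=S_\e^2u_0$. Averaging the last estimate against $\zeta$ and $\nabla\zeta$ gives
\[
\|u_1-u_0\|_{H^1}\le C\e^{1/2},\qquad\|\nabla^2S_\e u_0\|\le C\e^{-1/2}.
\]
Also $u_1$ vanishes where $\delta<2M'\e$. Hence $u_2=u_1+\e\chi_j(\cdot/\e)\partial_ju_1$ lies in $H_0^1(D_\e)$, and $\|u_2-u_0\|\le C\e^{1/2}$ by \eqref{smooth}. For $\varphi\in H_0^1(D_\e)$, \eqref{flux} gives
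\[
\int(A_\e\nabla u_2-\widehat A\nabla u_1)\cdot\nabla\varphi
=\e\int\big(a_{ik}\chi_j-E_{kij}\big)(x/\e)\,\partial_k\partial_ju_1\,\partial_i\varphi .
\]
By \eqref{smooth} this is $O(\e^{1/2})\|\nabla\varphi\|$. So $(L_\e+1)u_2-f$ has norm $O(\e^{1/2})$ in $H^{-1}(D_\e)$, and the energy estimate gives $\|R_\e f-u_2\|\le C\e^{1/2}$.
\end{proof}

\begin{lemma}\label{cell}
For $z\in\mathbb C^d$ with $|z|<c$, there are a periodic function $\Theta_z\in H^1_{per}(Y)$ of mean one and a number $p(z)$ such that
\[
-(\nabla+iz)\cdot A(\nabla+iz)\Theta_z=p(z).
\]
Both are bounded and holomorphic in $z$, and $p(z)=z\cdot z+O(|z|^3)$.
\end{lemma}

\begin{proof}
By Poincar\'e's inequality, the form of the operator is coercive on periodic functions of mean zero when $|z|$ is small. Solve for $\Theta_z-1$ in this space. The left side is then a constant $p(z)$, and the dependence on $z$ is holomorphic. Expanding at $z=0$ gives $\Theta_z=1+iz_j\chi_j+O(|z|^2)$ in $H^1(Y)$. Finally, $p(z)$ is the mean of $-iz\cdot A(\nabla+iz)\Theta_z$, which equals $z\cdot\widehat Az+O(|z|^3)$.
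\end{proof}

For real $\Phi$ we have $e^\Phi(-\Delta)e^{-\Phi}=P_s+P_a$, where
\[
P_s=-\Delta-|\nabla\Phi|^2,\qquad P_a=2\nabla\Phi\cdot\nabla+\Delta\Phi .
\]

\begin{lemma}[Rellich identity]\label{rel}
Let $w\in H_0^1(D)$ be real and compactly supported, with $\Delta w\in L^2(D)$, and let $\Phi$ be $C^3$ near $\supp w$. Then $\partial_nw\in L^2(\partial D)$, Green's formula holds for $w$, and
\begin{multline}\label{rellich}
\langle P_sw,P_aw\rangle_D=2\int_D\big[\nabla^2\Phi(\nabla w,\nabla w)+\nabla^2\Phi(\nabla\Phi,\nabla\Phi)w^2\big]\\
+\int_Dw\,\nabla\Delta\Phi\cdot\nabla w-\int_{\partial D}\partial_n\Phi\,|\partial_nw|^2 .
\end{multline}
The same identity holds if all operations are taken in a smooth metric conformal to the Euclidean one. It is unchanged if a constant is added to $P_s$.
\end{lemma}

\begin{proof}
For smooth functions this is integration by parts. In a bounded Lipschitz subdomain containing its support, $w$ is the sum of an $H^2$ Newtonian potential and a harmonic function with $H^1$ boundary values. The gradient of the latter has nontangential limits and a square integrable nontangential maximal function \cite{JK,Ve}. We may therefore integrate by parts on $D+te_d$ and let $t\downarrow0$. In the limit the tangential gradient of $w$ vanishes.
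\end{proof}

\section{Weighted convergence rates and the reduction lemma}

Fix $M_1\ge1$; in Section 4 it will depend only on $d$ and $M$. Throughout this section $\tau\ge1$ and $\e\tau\le c$. For a complex Lipschitz function $\Phi$, define $L_{\e,\Phi}=e^\Phi L_\e e^{-\Phi}$ by the form
\[
\int A_\e(\nabla v-v\nabla\Phi)\cdot(\nabla\bar\varphi+\bar\varphi\nabla\Phi),
\]
and define $L_{0,\Phi}$ in the same way with the identity matrix. When $\Phi=\eta\cdot x$ we use the subscript $\eta$.

Choose an even $b_0\in C_0^\infty(B_2)$ with $0\le b_0\le1$ and $b_0=1$ on $B_1$. Put
\[
\Lambda=\Lambda_0\tau,\qquad b(\xi)=\Lambda^2b_0(\xi/\Lambda),\qquad\Pi=\Op(b).
\]
Then $\|\nabla v\|^2+\langle\Pi v,v\rangle\ge\Lambda^2\|v\|^2$. If the constant $\Lambda_0$ is large and $|\nabla\Phi|\le4M_1\tau$, the operators $L_{\e,\Phi}+\Pi$ and $L_{\e,\Phi}+\Lambda^2$ are thus coercive for $\|\cdot\|_\tau$, and so are their homogenized versions. Let $G_{\e,\Phi}$ be the inverse of $L_{\e,\Phi}+\Pi$ on $H_0^1(D_\e)$, and $G_{0,\Phi}$ that of $L_{0,\Phi}+\Pi$ on $H_0^1(D)$. A tilde denotes the corresponding inverse on $H^1(\R^d)$. Coercivity gives
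\begin{equation}\label{energy}
\|G_{\e,\Phi}\,g\|_\tau\le C\tau^{-1}\|g\|_* .
\end{equation}

\begin{lemma}\label{wt}
Let $\varpi>0$ be bounded, with $\varpi(x)\le(1+M'\tau|x-y|)^2\varpi(y)$ for all $x,y$. If $\Lambda_0$ is large enough, each of the four inverses $G$ satisfies
\[
\|\varpi GF\|_\tau\le C\tau^{-1}\|\varpi F\|,\qquad\text{and}\qquad\|\varpi\Pi F\|\le C\tau^2\|\varpi F\| .
\]
\end{lemma}

\begin{proof}
Schur's test for the kernel of $\Pi$ gives $\|\varpi\Pi v-\Pi(\varpi v)\|\le C\Lambda\tau\|\varpi v\|$, with $C$ independent of $\Lambda_0\ge1$. This proves the second estimate. For the first, test the equation for $v=GF$ with $\varpi^2v$. Since $|\nabla\varpi|\le2M'\tau\varpi$, we get
\[
\tfrac\mu2\|\nabla(\varpi v)\|^2+\langle\Pi(\varpi v),\varpi v\rangle-C\Lambda\tau\|\varpi v\|^2\le\|\varpi F\|\,\|\varpi v\| .
\]
The negative term is absorbed when $\Lambda_0$ is large.
\end{proof}

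We now fix $\Lambda_0$. The weights $\omega$ and $\omega^2$ satisfy the hypothesis of Lemma \ref{wt} when $D\ne\R^d$.

\begin{lemma}\label{wrate}
If $\Phi$ is complex and $|\nabla\Phi|\le2M_1\tau$, then $\|G_{\e,\Phi}-G_{0,\Phi}\|\le Cs^2\tau^{-2}$.
\end{lemma}

\begin{proof}
Let $R_{\e,\Phi}$ and $R_{0,\Phi}$ be the inverses with $\Lambda^2$ in place of $\Pi$. The imaginary part of $\Phi$ acts on both by the same unitary conjugation, so in estimating their difference we may take $\Phi$ real. The function $z\mapsto R_{\e,z\Phi}-R_{0,z\Phi}$ is holomorphic and bounded by $C\tau^{-2}$ for $0\le\operatorname{Re}z\le2$. By Lemma \ref{rate} it is bounded by $C(\e\tau)^{1/2}\tau^{-2}$ for $\operatorname{Re}z=0$. The three lines theorem gives
\[
\|R_{\e,\Phi}-R_{0,\Phi}\|\le C(\e\tau)^{1/4}\tau^{-2}=Cs^2\tau^{-2}.
\]
Put $\Pi'=\Lambda^2-\Pi$. The resolvent identities $G=R+G\Pi'R=R+R\Pi'G$ imply
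\[
G_{\e,\Phi}-G_{0,\Phi}=(I+G_{\e,\Phi}\Pi')(R_{\e,\Phi}-R_{0,\Phi})(I+\Pi'G_{0,\Phi}),
\]
and the outer factors are bounded.
\end{proof}

From now on $\Phi$ is real, and for some $\eta\in\R^d$ and $0<\ell\le1/2$,
\begin{equation}\label{near}
|\eta|\le M_1\tau,\qquad|\nabla\Phi-\eta|\le M_1\ell\tau\quad\text{in }\R^d .
\end{equation}
The next lemma compares the homogenization error with $H=\widetilde G_{\e,\eta}-\widetilde G_{0,\eta}$, the error in the whole space for a linear weight.

\begin{lemma}\label{struct}
For $F\in L^2(\R^d)$,
\[
\|(G_{\e,\Phi}-G_{0,\Phi}-H)F\|\le Cs\tau^{-2}\big(\|\omega F\|+\ell\|F\|\big).
\]
\end{lemma}

\begin{proof}
Lemma \ref{wrate} applies to $\Phi_z=\eta\cdot x+z(\Phi-\eta\cdot x)$ for $|z|\le1/\ell$, and the inverses are holomorphic in $z$. By the Schwarz lemma, the values of $G_{\e,\Phi_z}-G_{0,\Phi_z}$ at $z=1$ and $z=0$ differ by at most $C\ell s^2\tau^{-2}$.

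It remains to estimate $T=G_{\e,\eta}-G_{0,\eta}-H$, which is zero if $D=\R^d$. Lemma \ref{wrate} gives $\|T\|\le Cs^2\tau^{-2}$. We claim that also
\begin{equation}\label{loc}
\|TF\|\le C\tau^{-2}\|\omega^2F\| .
\end{equation}
Let $y=\widetilde G_{\e,\eta}F$ and $\vartheta=\min\{1,(\tau\delta-1)_+\}$. Since $M'\e\tau<1$, we have $\vartheta y\in H_0^1(D_\e)$. The function $G_{\e,\eta}F-\vartheta y$ solves the Dirichlet problem in $D_\e$ with datum $(L_{\e,\eta}+\Pi)((1-\vartheta)y)$. By \eqref{energy} and Lemma \ref{wt},
\[
\|G_{\e,\eta}F-y\|_\tau\le C\|(1-\vartheta)y\|_\tau\le C\|\omega^2y\|_\tau\le C\tau^{-1}\|\omega^2F\| .
\]
The same holds for the homogenized operator, and \eqref{loc} follows. Now apply the norm bound to $F1_{\{\omega\ge s\}}$ and \eqref{loc} to $F1_{\{\omega<s\}}$. Each part contributes at most $Cs\tau^{-2}\|\omega F\|$.
\end{proof}

\begin{lemma}[Reduction lemma]\label{red}
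There is an operator $\mathcal R$ of convolution with a real Schwartz function $J$ satisfying
\begin{equation}\label{ker}
|J(x)|\le Cs\tau^{d+2}(1+\tau|x|)^{-d-3},
\end{equation}
for which the following holds. If $v\in H_0^1(D_\e)$ and $L_{\e,\Phi}v=g$ in $D_\e$, then $w=G_{0,\Phi}\Pi v\in H_0^1(D)$ satisfies
\begin{align}
\|v-w\|&\le Cs\|v\|+C\tau^{-2}\|g\|_*,\label{red1}\\
\|(L_{0,\Phi}-\mathcal R)w\|_D&\le C\|g\|_*+Cs\tau^2\big(\|\omega w\|+\ell\|v\|\big).\label{red2}
\end{align}
\end{lemma}

\begin{proof}
We first show that $\Pi H\Pi$ is a Fourier multiplier. For $|\xi|\le3\Lambda$ put
\[
p_\e(\xi)=\e^{-2}p\big(\e(\xi+i\eta)\big),\qquad p_0(\xi)=(\xi+i\eta)\cdot(\xi+i\eta).
\]
Then $\operatorname{Re}(p_0+b)\ge\Lambda^2/2$. By Lemma \ref{cell} and Cauchy's estimates, $|\partial^\alpha(p_\e-p_0)|\le C_\alpha\e\tau^{3-|\alpha|}$. Hence
\[
a=\frac b{p_\e+b}-\frac b{p_0+b}
\]
is smooth, is supported in $B_{2\Lambda}$, and satisfies $|\partial^\alpha a|\le C_\alpha(\e\tau)\tau^{-|\alpha|}$. In particular $|a|\le1/2$.

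If $\widehat F$ is supported in $B_{2\Lambda}$, then
\[
\widetilde G_{\e,\eta}F(x)=(2\pi)^{-d}\int e^{ix\cdot\xi}\,\Theta_{\e(\xi+i\eta)}(x/\e)\,\frac{\widehat F(\xi)}{p_\e(\xi)+b(\xi)}\,d\xi .
\]
To check this, expand $\Theta$ in a Fourier series. Since $\e\Lambda$ is small, different modes give terms with disjoint spectra, so the integral belongs to $H^1(\R^d)$. Only the constant mode, which equals one, meets the support of $b$. Thus $\Pi$ replaces $\Theta$ by $b(\xi)$, while $L_{\e,\eta}$ replaces it by $p_\e(\xi)$. This proves the formula, and it shows that
\[
\Pi H\Pi=\Op(a)\Pi .
\]
Define $\mathcal R=\Op\big(ab/(1-a)\big)$. The symbol bounds give \eqref{ker}. The kernel is real because $p(-\bar z)=\overline{p(z)}$.

Since $v=G_{\e,\Phi}(g+\Pi v)$, we have
\[
v-w=G_{\e,\Phi}\,g+(G_{\e,\Phi}-G_{0,\Phi})\Pi v .
\]
So \eqref{red1} follows from \eqref{energy} and Lemma \ref{wrate}. Put $y=\Pi(v-w)$. The definition of $w$ says that $L_{0,\Phi}w=y$ in $D$. By Lemma \ref{struct},
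\[
y=\Op(a)\Pi v+y_1,\qquad\|y_1\|\le C\|g\|_*+Cs\big(\|\omega\Pi v\|+\ell\tau^2\|v\|\big).
\]
Substituting $\Pi v=\Pi w+y$ and solving for $y$, we find $\|y-\mathcal Rw\|\le2\|y_1\|$. It follows that
\[
\|\omega\Pi v\|\le\|\omega(\Pi+\mathcal R)w\|+2\|y_1\|\le C\tau^2\|\omega w\|+2\|y_1\| .
\]
We insert this into the bound for $y_1$ and absorb $Cs\|y_1\|$. This gives \eqref{red2}.
\end{proof}

\section{Carleman estimate}

Let $u$ and $\phi$ be as in Theorem \ref{T2}, and assume
\begin{equation}\label{par}
\kappa\tau\ge C,\qquad s\le c\kappa^2,\qquad\tau^{-1/2}\le\ell\le c\kappa .
\end{equation}
Fix $x_0\in\supp u$. If $\dist(x_0,\partial\Omega)\ge2\ell$, take $D=D_\e=\R^d$. Otherwise take the local sets $D$ and $D_\e$ of Subsection \ref{not}. In both cases $D_\e$ agrees with $\Omega_\e$ in $B(x_0,\ell)$.

In the second case, each $x\in D\cap B(x_0,4\ell)$ lies within $C\ell$ of the point of $\partial D$ below it. Since $\ell\le c\kappa$, condition \eqref{T} gives
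\begin{equation}\label{trans}
\nabla\phi\cdot\nabla\delta\ge\kappa/2\qquad\text{a.e. in }D\cap B(x_0,4\ell).
\end{equation}
Cut off the difference between $\phi$ and its tangent plane at $x_0$. This gives a function $\Phi$ on $\R^d$ which equals $\tau\phi$ in $B(x_0,4\ell)$, satisfies \eqref{near} with $\eta=\tau\nabla\phi(x_0)$, and has $|\nabla^2\Phi|\le C\tau$. Let $\mathcal R$ be given by Lemma \ref{red}.

\begin{lemma}\label{model}
Let $w\in H_0^1(D)$ be real and supported in $B(x_0,3\ell)$, with $\Delta w\in L^2(D)$. Then
\[
(\kappa\tau)^{1/2}\|w\|_\tau+\kappa\tau^2\|\omega w\|\le C\|(L_{0,\Phi}-\mathcal R)w\|_D .
\]
\end{lemma}

\begin{proof}
Write $-\mathcal R=\mathcal R_s+\mathcal R_a$, according to the even and odd parts of the kernel. By \eqref{ker} and Schur's test, each of these operators has norm at most $Cs\tau^2$, with or without the weight $\omega$. Its commutator with a Lipschitz function $\psi$ has norm at most $Cs\tau\|\nabla\psi\|_\infty$. Put
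\[
X_s=\|(P_s+\mathcal R_s)w\|_D,\qquad X_a=\|(P_a+\mathcal R_a)w\|_D,\qquad X_b=\|\partial_nw\|_{\partial D}.
\]
Then
\begin{equation}\label{expand}
\|(L_{0,\Phi}-\mathcal R)w\|_D^2=X_s^2+X_a^2+2\langle P_sw,P_aw\rangle_D+2(I_1+I_2+I_3),
\end{equation}
where $I_1=\langle P_sw,\mathcal R_aw\rangle_D$, $I_2=\langle\mathcal R_sw,P_aw\rangle_D$ and $I_3=\langle\mathcal R_sw,\mathcal R_aw\rangle_D$.

\textbf{Part 1}: a Hardy inequality. By \eqref{trans},
\[
\langle P_aw,\omega w\rangle=-\int w^2\,\nabla\Phi\cdot\nabla\omega\ge\tfrac12\kappa\tau^2\|\omega w\|^2 .
\]
The kernel of $\mathcal R_a$ is odd, and $|\omega(x)-\omega(y)|\le M'\tau|x-y|\,\omega(x)\omega(y)$. Therefore
\[
|\langle\mathcal R_aw,\omega w\rangle|\le C\tau\iint|J(x-y)||x-y|\,|\omega w|(x)\,|\omega w|(y)\le Cs\tau^2\|\omega w\|^2 .
\]
Since $\omega w$ vanishes outside $D$ and $s\le c\kappa$, we obtain
\begin{equation}\label{hardy}
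\kappa\tau^2\|\omega w\|\le CX_a .
\end{equation}

\textbf{Part 2}: the main term. The function $\beta=\nabla^2\phi(\nu,\nu)$ is Lipschitz. By \eqref{H} and Young's inequality,
\[
\nabla^2\phi(\xi,\xi)+\beta|\xi|^2\ge\tfrac\kappa2|\xi|^2-C\kappa^{-1}(\nabla\phi\cdot\xi)^2\qquad\text{for all }\xi\in\R^d .
\]
So the bracket in \eqref{rellich} is at least
\[
\tfrac12\kappa\tau|\nabla w|^2-C(\kappa\tau)^{-1}(\nabla\Phi\cdot\nabla w)^2-\tau\beta\big(|\nabla w|^2-|\nabla\Phi|^2w^2\big).
\]
Pairing $(P_s+\mathcal R_s)w$ with $\beta w$ gives
\[
\Big|\int\beta\big(|\nabla w|^2-|\nabla\Phi|^2w^2\big)\Big|\le CX_s\|w\|+C(s+\tau^{-1})\|w\|_\tau^2 .
\]
Pairing it with $w$ gives $\|w\|_\tau^2\le C\|\nabla w\|^2+CX_s\|w\|$. Also $\|\nabla\Phi\cdot\nabla w\|\le X_a+C(s\tau+1)\|w\|_\tau$. The term of \eqref{rellich} with third derivatives is at most $C\|w\|_\tau^2$, and the boundary term is at least $\kappa\tau X_b^2$. Hence
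\begin{multline*}
\langle P_sw,P_aw\rangle_D\ge c\kappa\tau\|w\|_\tau^2+\kappa\tau X_b^2-CX_s\|w\|_\tau-C(\kappa\tau)^{-1}X_a^2\\
-C\big(1+s\tau+s^2\tau/\kappa\big)\|w\|_\tau^2 .
\end{multline*}
In view of \eqref{par}, this gives
\begin{equation}\label{main}
\langle P_sw,P_aw\rangle_D\ge c\kappa\tau\|w\|_\tau^2+\kappa\tau X_b^2-\tfrac18(X_s^2+X_a^2).
\end{equation}

\textbf{Part 3}: the cross terms. Antisymmetry gives $\langle\nabla w,\mathcal R_a\nabla w\rangle=0$. By Green's formula,
\[
I_1=-\int_{\partial D}\partial_nw\,\mathcal R_aw-\tfrac12\big\langle[\,|\nabla\Phi|^2,\mathcal R_a]w,w\big\rangle .
\]
For $x\in\partial D$ we have $\omega(y)^{-1}\le1+M'\tau|x-y|$. So Schur's test between $\R^d$ and $\partial D$ gives $\|\mathcal R_aw\|_{\partial D}\le Cs\tau^{5/2}\|\omega w\|$. Thus
\[
|I_1|\le Cs\tau^{5/2}\|\omega w\|X_b+Cs\tau\|w\|_\tau^2 .
\]
Integration by parts in $\R^d$ gives $I_2=-\langle[\mathcal R_s,\nabla\Phi]w,\nabla w\rangle$, so $|I_2|\le Cs\tau\|w\|_\tau^2$. Finally, $\langle\mathcal R_sw,\mathcal R_aw\rangle=0$ in $\R^d$, and $\omega=1$ outside $D$. Hence $|I_3|\le Cs^2\tau^4\|\omega w\|^2$. With \eqref{hardy} these bounds yield
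\[
|I_1+I_2+I_3|\le Cs\tau\|w\|_\tau^2+\kappa\tau X_b^2+Cs^2\kappa^{-3}X_a^2 .
\]
By \eqref{main} and \eqref{par}, the right side of \eqref{expand} is therefore at least $\frac12X_a^2+c\kappa\tau\|w\|_\tau^2$. Together with \eqref{hardy}, this proves the lemma.
\end{proof}

\begin{lemma}\label{local}
Let $v\in H_0^1(D_\e)$ be real and supported in $B(x_0,\ell)$, with $L_{\e,\Phi}v=g$ in $D_\e$. Then
\[
(\kappa\tau)^{1/2}\|v\|_\tau\le C\|g\|_*+C(s\tau\ell+\ell^{-1})\|v\|_\tau ,
\]
where $C$ is independent of $\ell$.
\end{lemma}

\begin{proof}
Let $w=G_{0,\Phi}\Pi v$. Take $\psi\in C_0^\infty(B(x_0,3\ell))$ with $0\le\psi\le1$, $\psi=1$ on $B(x_0,2\ell)$ and $|\nabla^j\psi|\le C\ell^{-j}$. Lemma \ref{wt}, with the weights $1$ and $1+\tau\min\{\ell,\dist(x,B(x_0,\ell))\}$, gives
\[
\|w\|_\tau\le C\tau\|v\|,\qquad\|(1-\psi)w\|\le C(\tau\ell)^{-1}\|v\| .
\]
In particular $\|[L_{0,\Phi}-\mathcal R,\psi]w\|\le C\tau\ell^{-1}\|v\|$. We apply Lemma \ref{model} to $\psi w$ and use \eqref{red2}:
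\[
(\kappa\tau)^{1/2}\tau\|\psi w\|+\kappa\tau^2\|\omega\psi w\|\le C\|g\|_*+Cs\tau^2\|\omega\psi w\|+C(s\tau\ell+\ell^{-1})\tau\|v\| .
\]
The second term on the right is absorbed. Since $v=\psi v$, \eqref{red1} gives $\|v\|\le2\|\psi w\|+C\tau^{-2}\|g\|_*$. By \eqref{energy}, $\|v\|_\tau\le C\tau\|v\|+C\tau^{-1}\|g\|_*$. These three estimates prove the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Cover $\supp u$ by balls $B(x_j,\ell)$ with centers in $\supp u$ and bounded overlap. Take cut-off functions $\psi_j$ supported in these balls, with $\sum\psi_j^2=1$ near $\supp u$ and $|\nabla\psi_j|\le C/\ell$. Put $v=e^{\tau\phi}u$.

We move the lower order terms to the right side and use \eqref{prod}. Then $\psi_jv$ satisfies the equation of Lemma \ref{local} with a datum $g_j$ such that
\[
\|g_j\|_*\le C\big\|e^{\tau\phi}(|f|+\tau|F|)\big\|_{B(x_j,\ell)}+C\ell^{-1}\big\||\nabla v|+\tau|v|\big\|_{B(x_j,\ell)} .
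\]
Squaring and summing over $j$ gives
\[
(\kappa\tau)^{1/2}\|v\|_\tau\le C\big\|e^{\tau\phi}(|f|+\tau|F|)\big\|_U+C(s\tau\ell+\ell^{-1})\|v\|_\tau .
\]
Choose $\ell=C'(\kappa\tau)^{-1/2}$ with $C'$ large. Then
\[
s\tau\ell+\ell^{-1}=\big(C's/\kappa+1/C'\big)(\kappa\tau)^{1/2}.
\]
If $\tau\ge C\kappa^{-3}$ and $\e\tau\le c\kappa^{16}$ with suitable constants, then \eqref{par} holds and the last term is absorbed. This gives \eqref{car}.
\end{proof}

\section{Doubling inequality}

Take $x_0=0$ and rescale so that $R=1$. By choosing $R_0$ small, we may assume that $\Omega=D$, that $\Omega_\e=D_\e$, that \eqref{a5} holds in $B_2$, that the lower order coefficients are bounded by $1$, and that
\[
\int_0^2\varrho(t)\,\frac{dt}t\le\theta,
\]
where $\theta>0$ is a small constant chosen below. Fix $0<r\le1/4$. For $r/4\le t\le1$ define
\begin{gather*}
k(t)=24M'\int_0^2\frac{t\,\varrho(a)}{t^2+a^2}\,da+\theta\Big(\frac rt\Big)^{1/20}+\theta t^{1/2},\\
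m(t)=\exp\Big(C_1\int_t^1k(a)\,\frac{da}a\Big),\qquad h(t)=\int_t^1m(a)\,\frac{da}a .
\end{gather*}
Restricting the integral in $k$ to $(t,2t)$ shows that $k\ge6M'\varrho$. Moreover,
\[
|(t\partial_t)^jk|\le Ck\quad(j\le3),\qquad\sup k+\int_{r/4}^1k(t)\,\frac{dt}t\le CM'\theta ,
\]
with an absolute constant $C$. We first choose $C_1$ large, depending only on $d$. We then choose $\theta$ so small that $1\le m\le2$, $k\le1/100$, and $C_1k$ is small. From then on, constants may depend on $C_1$ and $\theta$. On $\mathcal A=\{r/4\le|x|\le1\}$ we put
\[
\phi(x)=h(|x|)+k(|x|)\frac{x_d}{|x|},\qquad\mathcal W(x)=k(|x|)\,|x|^{-2}e^{2\tau\phi(x)} .
\]

\begin{lemma}\label{weight}
In $\mathcal A$ we have $|x||\nabla\phi|\ge1/2$ and $|x|^j|\nabla^j\phi|\le C$ for $j=1,2,3$. For unit vectors $\xi\perp\nu$,
\begin{equation}\label{HT}
|x|^2\big(\nabla^2\phi(\nu,\nu)+\nabla^2\phi(\xi,\xi)\big)\ge k,\qquad\text{and}\qquad|x|\,\nabla\phi\cdot n\le-\frac k{2M'}\quad\text{a.e. on }\partial D .
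\end{equation}
Furthermore, let $\tau\ge C$, and let $y\in H_0^1(D)$ be supported in the interior of $\mathcal A$, with $\Delta y\in L^2(D)$. Then
\begin{equation}\label{lap}
\tau^3\int\mathcal Wy^2\,dx\le\int_De^{2\tau\phi}|x|^2|\Delta y|^2\,dx .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $C$ and $O(\cdot)$ depend only on $d$. With $\hat x=x/|x|$,
\begin{align*}
|x|\nabla\phi&=-(m+O(k))\hat x+ke_d,\\
|x|^2\nabla^2\phi&=m(2\hat x\otimes\hat x-I)+C_1km\,\hat x\otimes\hat x+O(k).
\end{align*}
The bounds on the derivatives follow. Since $(\hat x\cdot\nu)^2\ge1-Ck^2$, the first expression in \eqref{HT} is at least $(2m+C_1km)(1-Ck^2)-2m-Ck\ge k$. By \eqref{a5} and $e_d\cdot n\le-1/M'$, the second is at most $3\varrho-k/M'\le-k/(2M')$.

For \eqref{lap} we use the metric $|x|^{-2}dx^2$ of the cylinder $\R\times S^{d-1}$, with axial variable $\sigma=-\log|x|$. Put $\Phi=\tau\phi$ and $w=e^\Phi|x|^{(d-2)/2}y$. Then
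\[
-e^\Phi|x|^{(d+2)/2}\Delta y=(P_s+P_a)w,
\]
where the operators on the right are formed in the cylinder metric and $P_s$ includes the constant $(d-2)^2/4$. In this metric,
\[
\nabla\Phi=\tau\big(m\,\partial_\sigma+O(k)\big),\qquad\nabla^2\Phi=\tau\big(C_1km\,d\sigma^2+O(k)\big),\qquad|\nabla\Delta\Phi|\le CC_1\tau k .
\]
The boundary term in \eqref{rellich} is nonnegative by \eqref{HT}. Thus, for $\tau\ge C_1$,
\[
\langle P_sw,P_aw\rangle\ge(C_1-C)\tau^3\int kw^2-C\tau\int k|\nabla w|^2 .
\]
Pairing $P_sw$ with $kw$ gives $\int k|\nabla w|^2\le2\|P_sw\|\|kw\|+C\tau^2\int kw^2$. For $C_1$ large we conclude that $\|(P_s+P_a)w\|^2\ge\tau^3\int kw^2$, the norms being taken over $D$. This is \eqref{lap}.
\end{proof}

\begin{lemma}\label{approx}
Let $D$ and $D_\e$ be as in Subsection \ref{not}, and suppose that the lower order coefficients are bounded by $\beta\le1$. If $u$ is a Dirichlet solution in $B_4$, there is $w\in H_0^1(D)$ with
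\[
\|u-w\|_{B_2}+\|\Delta w\|_{D\cap B_2}\le C\big(\e^{1/4}+\beta^{3/4}\big)\|u\|_{B_4}.
\]
\end{lemma}

\begin{proof}
We may assume $\e+\beta\le1$ and $\|u\|_{B_4}=1$. Let $\Lambda=(\e+\beta)^{-1/10}$, and let $R_\e,R_0$ be as in Lemma \ref{rate}. Take $\psi\in C_0^\infty(B_{7/2})$ equal to one on $B_3$. By \eqref{prod} and Caccioppoli's inequality,
\[
(L_\e+\Lambda^2)(\psi u)=\Lambda^2\psi u+g_1+g_2 .
\]
Here $g_1$ is of the form $f+\dv F$ with $f,F$ supported outside $B_3$ and $\|f\|+\|F\|\le C$, and $\|g_2\|_{H^{-1}}\le C\beta$. The energy estimate gives $\|R_\e g_2\|\le C\beta/\Lambda$. The energy estimate with the weight $\exp(-c\Lambda\min\{|x|,3\})$ gives $\|R_\e g_1\|_{B_2}\le Ce^{-c\Lambda}$.

Put $w=\Lambda^2R_0(\psi u)$. Then $-\Delta w=\Lambda^2(u-w)$ in $D\cap B_2$. By Lemma \ref{rate},
\[
\Lambda^2\|u-w\|_{B_2}\le C\big(\e^{1/2}\Lambda^{5/2}+\beta\Lambda+\Lambda^2e^{-c\Lambda}\big)\le C\big(\e^{1/4}+\beta^{3/4}\big).\qedhere
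\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
It suffices to treat $r\le1/4$. Larger radii follow from the case $r=1/4$ and the hypothesis. Let $\tau=C_2N$ with $C_2$ large, assume $\e\tau\le cr$, and put $r_1=r\tau^5$.

Take a radial cut-off function $\psi$ which equals one for $r\le|x|\le3/4$ and is supported in $\{r/2\le|x|\le7/8\}$. Using a dyadic partition of unity, write
\[
\psi=\psi_*+\sum_{t\le r_1}\psi_t ,
\]
where $t$ runs over dyadic numbers and $\psi_t$ is supported in $\{t/2\le|x|\le2t\}$. The function $\psi_*$, which may be zero, is supported in $\{|x|\ge r_1/2\}$. Its gradient is supported in $\{|x|\le2r_1\}\cup\{|x|\ge3/4\}$. All these functions have derivatives of order $j$ bounded by $C|x|^{-j}$. Note that
\begin{equation}\label{klow}
k(|x|)\ge c\tau^{-1/4}\qquad\text{if }|x|\le4r_1\text{ or }|x|\ge1/2,
\end{equation}
and that $\mathcal W$ is comparable to a constant on each ball $B(x,C|x|/\tau)\subset\mathcal A$.

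\textbf{Part I}: small scales. Rescale by the factor $t$ and apply Theorem \ref{T2} to $\psi_tu$, with $r_0=1/16$ and $\kappa=ck(t)$. Lemma \ref{weight} verifies the conditions on the weight. We have $\tau\ge C\kappa^{-3}$ by \eqref{klow}. Since $r/t\le4$, $\kappa^{16}\ge c(r/t)^{4/5}$ and $\e\tau/r$ is small, we also have $\e\tau/t\le c\kappa^{16}$.

The right side of \eqref{car} is computed from \eqref{prod}. We bound the gradient in it by Caccioppoli's inequality on balls of radius $t/\tau$. Using \eqref{klow} once more, we obtain
\begin{equation}\label{small}
\tau^3\int\mathcal W\psi_t^2u^2\le C\tau^2\int_{\mathcal A_t}e^{2\tau\phi}|x|^{-2}u^2\le C\tau^{9/4}\int_{\mathcal A_t}\mathcal Wu^2,
\end{equation}
where $\mathcal A_t=\mathcal A\cap\{t/4\le|x|\le4t\}$.

\textbf{Part II}: large scales. Cover $\supp\psi_*$ by balls $B^i=B(x_i,\rho_i)$, with $x_i\in\supp\psi_*$ and $\rho_i=|x_i|/\tau$, whose fixed dilates have bounded overlap. Let $\{\varphi_i\}$ be a subordinate partition of unity with $|\nabla^j\varphi_i|\le C\rho_i^{-j}$. Lemma \ref{approx}, rescaled to $B^i$, provides $w_i\in H_0^1(D)$. Put $y=\sum\varphi_iw_i$. On $D\cap B^j$, near $\supp\psi_*$,
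\[
\Delta y=\sum_i\varphi_i\Delta w_i+\sum_i[\Delta,\varphi_i](w_i-w_j).
\]
We apply Caccioppoli's inequality to $w_i-w_j$ in $2B^i\cap2B^j$, and to $w_i$ in $2B^i$. With $E_j=D\cap B^j\cap\supp\psi_*$ this gives
\[
\|u-y\|_{E_j}+\rho_j^2\|\Delta y\|_{E_j}\le C\alpha_j\|u\|_{CB^j},\qquad\rho_j\|\nabla y\|_{E_j}\le C\|u\|_{CB^j},
\]
where $\alpha_j=(\e/\rho_j)^{1/4}+\rho_j^{3/4}$. Since $t=|x_j|\ge r\tau^5/2$,
\[
\alpha_j^2\le2(r/t)^{1/2}+2(t/\tau)^{3/2}\le C\tau^{-3/2}k(t).
\]
Now apply \eqref{lap} to $\psi_*y$. The term $\psi_*\Delta y$ contributes at most $C\tau^4\tau^{-3/2}\int_{\mathcal A}\mathcal Wu^2$. By \eqref{klow}, the terms with derivatives of $\psi_*$ contribute at most $C\tau^{9/4}\int_{\mathcal A}\mathcal Wu^2$. Replacing $y$ by $u$ on the left costs $C\tau^{3/2}\int_{\mathcal A}\mathcal Wu^2$. Therefore
\begin{equation}\label{large}
\tau^3\int\mathcal W\psi_*^2u^2\le C\tau^{5/2}\int_{\mathcal A}\mathcal Wu^2 .
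\end{equation}

\textbf{Part III}: conclusion. Add \eqref{small} over $t$ to \eqref{large}. For large $\tau$, absorption gives
\begin{equation}\label{three}
\int_{r\le|x|\le3/4}\mathcal Wu^2\le\int_{r/4\le|x|\le r}\mathcal Wu^2+\int_{3/4\le|x|\le1}\mathcal Wu^2 .
\end{equation}
Let $\mathcal W_0$ be the infimum of $\mathcal W$ on $\{r/4\le|x|\le1/2\}$. We have $h(1/2)-h(3/4)\ge\log(3/2)$, $k\le1/100$ and $k(t)t^{-2}\ge\theta$. Hence $\mathcal W\le Ce^{-\tau/2}\mathcal W_0$ for $|x|\ge3/4$. By the hypothesis on $u$, if $C_2$ is large, the last integral in \eqref{three} is at most
\[
Ce^{2N-\tau/2}\,\mathcal W_0\|u\|_{B_{1/2}}^2\le\frac12\int_{r\le|x|\le1/2}\mathcal Wu^2+\frac12\mathcal W_0\|u\|_{B_r}^2 .
\]
It follows that
\[
\int_{r\le|x|\le2r}\mathcal Wu^2\le3\Big(\sup_{r/4\le|x|\le r}\mathcal W\Big)\|u\|_{B_r}^2 .
\]
On $\{r/4\le|x|\le2r\}$ the weight $\mathcal W$ varies by a factor of at most $e^{C\tau}$. Thus $\|u\|_{B_{2r}}\le e^{C\tau}\|u\|_{B_r}$, which is \eqref{doub}.
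\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C1}}]
Rescale so that $x_0=0$ and $r=1$. Then $\e\le1/(CN)$, and Theorem \ref{T1} gives $\|u\|_{B_1}\le e^{CN}\|u\|_{B_{1/8}}$. Put $\mathcal N=\Omega\setminus\Sigma_{2\e}$ and $\mathcal E=\e^{-1/2}\|\nabla u\|_{\mathcal N\cap B_1}$. Integration along vertical lines gives
\begin{gather*}
\|u\|_{\mathcal N\cap B_{7/8}}\le C\e^{3/2}\mathcal E,\\
\|\varphi\|_{\mathcal N}\le C\e^{1/2}\|\varphi\|_{H^1}\quad\text{for }\varphi\in H_0^1(B_{7/8}).
\end{gather*}
Let $\vartheta$ equal one on $\Sigma_{2\e}$ and vanish outside $\Sigma_{3\e/2}$, with $|\nabla\vartheta|\le C/\e$. By \eqref{prod} and these two bounds, $\mathcal L_\e(\vartheta u)$ has norm at most $C\mathcal E$ in $H^{-1}(B_{7/8})$. So it equals $\dv F$ in the whole ball $B_{7/8}$, with $\|F\|\le C\mathcal E$.

The function $\vartheta u$ vanishes in $B(y,c)$, where $y=-e_d/4$. Let $\psi\in C_0^\infty(B(y,9/16))$ equal one on $B(y,1/2)$. We apply Theorem \ref{T2} in $\R^d$ to $\psi\vartheta u$, with $\phi=|x-y|^{-1}$. The eigenvalues of $\nabla^2\phi$ are $2|x-y|^{-3}$ in the radial direction and $-|x-y|^{-3}$ in the others, so \eqref{H} holds. Since $B_{1/8}\subset B(y,3/8)$, Caccioppoli's inequality gives, for $C\le\tau\le c/\e$,
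\[
\|u\|_{B_{1/8}}\le e^{C\tau}\mathcal E+Ce^{-\tau/2}\|u\|_{B_1}.
\]
We take $\tau$ to be a large multiple of $N$ and absorb the last term. This gives $\|u\|_{B_1}\le e^{CN}\mathcal E$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C2}}]
We have $\lambda\ge c$. We may assume that $\e\sqrt\lambda$ is small, since otherwise both balls contain $\Omega$. Normalize $\|u\|=1$, and put $\mathcal M(x,r)=\|u\|_{B(x,r)}$.

The function $e^{\sqrt\lambda\,t}u(x)$ is a Dirichlet solution for $L_\e-\partial_t^2$ in $\R\times\Omega_\e$. The domain $\R\times\Omega$ satisfies \eqref{a5} at all points of its closure. Let $R=R_0$, and suppose that
\begin{equation}\label{low}
\mathcal M(x,R/4)\ge e^{-C'\sqrt\lambda}.
\end{equation}
Then Theorem \ref{T1} applies at $(0,x)$, with $N$ a multiple of $\sqrt\lambda$ depending on $C'$. Comparing balls with cylinders, we get $\mathcal M(x,2r)\le e^{C\sqrt\lambda}\mathcal M(x,r)$ for $C\e\sqrt\lambda\le r\le R/8$. In particular $\mathcal M(x,R/8)\ge e^{-C\sqrt\lambda}$. So \eqref{low} holds, with a larger $C'$, at every point within distance $R/8$ of $x$.

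Inequality \eqref{low} holds at some point of $\overline\Omega$, and $\Omega$ is bounded and connected. After a bounded number of steps it holds at all points. This proves the estimate for $r\le R/8$. For larger $r$ it follows from the lower bound on $\mathcal M(x,R/8)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AE} V. Adolfsson, L. Escauriaza, $C^{1,\alpha}$ domains and unique continuation at the boundary, Comm. Pure Appl. Math. 50 (1997).
\bibitem{AEK} V. Adolfsson, L. Escauriaza, C. Kenig, Convex domains and unique continuation at the boundary, Rev. Mat. Iberoamericana 11 (1995).
\bibitem{AKS1} S. Armstrong, T. Kuusi, C. Smart, Large-scale analyticity and unique continuation for periodic elliptic equations, Comm. Pure Appl. Math. 76 (2023).
\bibitem{AKS2} S. Armstrong, T. Kuusi, C. Smart, Optimal unique continuation for periodic elliptic equations on large scales, arXiv:2107.14248.
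\bibitem{BHL} F. Boyer, F. Hubert, J. Le Rousseau, Discrete Carleman estimates for elliptic operators in arbitrary dimension and applications, SIAM J. Control Optim. 48 (2010).
\bibitem{CV} C. Conca, M. Vanninathan, Homogenization of periodic structures via Bloch decomposition, SIAM J. Appl. Math. 57 (1997).
\bibitem{DF} H. Donnelly, C. Fefferman, Nodal sets of eigenfunctions: Riemannian manifolds with boundary, in: Analysis, et cetera, Academic Press, 1990.
\bibitem{FRRS} A. Fern\'andez-Bertolin, L. Roncal, A. R\"uland, D. Stan, Discrete Carleman estimates and three balls inequalities, arXiv:2003.00491.
\bibitem{Fi} N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, J. Math. Sci. 106 (2001).
\bibitem{Ho} L. H\"ormander, Linear Partial Differential Operators, Springer, 1963.
\bibitem{JK} D. Jerison, C. Kenig, The Neumann problem on Lipschitz domains, Bull. Amer. Math. Soc. 4 (1981).
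\bibitem{KLS} C. Kenig, F. Lin, Z. Shen, Convergence rates in $L^2$ for elliptic homogenization problems, Arch. Ration. Mech. Anal. 203 (2012).
\bibitem{KP} C. Kenig, C. Prange, Uniform Lipschitz estimates in bumpy half-spaces, Arch. Ration. Mech. Anal. 216 (2015).
\bibitem{KZ} C. Kenig, J. Zhu, Propagation of smallness in elliptic periodic homogenization, arXiv:1912.06720.
\bibitem{KZZ} C. Kenig, J. Zhu, J. Zhuge, Doubling inequalities and nodal sets in periodic elliptic homogenization, arXiv:2101.04841.
\bibitem{KT} H. Koch, D. Tataru, Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients, Comm. Pure Appl. Math. 54 (2001).
\bibitem{KN} I. Kukavica, K. Nystr\"om, Unique continuation on the boundary for Dini domains, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{LS} F. Lin, Z. Shen, Nodal sets and doubling conditions in elliptic homogenization, Acta Math. Sin. (Engl. Ser.) 35 (2019).
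\bibitem{Sa} G. Savar\'e, Regularity results for elliptic equations in Lipschitz domains, J. Funct. Anal. 152 (1998).
\bibitem{Sh} Z. Shen, Boundary estimates in elliptic homogenization, Anal. PDE 10 (2017).
\bibitem{Su} T. Suslina, Homogenization of the Dirichlet problem for elliptic systems: $L_2$-operator error estimates, Mathematika 59 (2013).
\bibitem{Ve} G. Verchota, Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains, J. Funct. Anal. 59 (1984).
\bibitem{Xu} Q. Xu, Convergence rates for general elliptic homogenization problems in Lipschitz domains, SIAM J. Math. Anal. 48 (2016).
\bibitem{Zh} Y. Zhang, A Carleman-type inequality in elliptic periodic homogenization, arXiv:2102.06891.
\bibitem{Zg} J. Zhuge, Regularity theory of elliptic systems in $\e$-scale flat domains, Adv. Math. 379 (2021).
\end{thebibliography}

\end{document}
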